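\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}[defi]{Remark}
\newtheorem{question}[defi]{Question}
\theoremstyle{plain}
\newtheorem{theo}[defi]{Theorem}
\newtheorem{prop}[defi]{Proposition}
\newtheorem{lemma}[defi]{Lemma}

\newcommand{\zz}{\mathbb{Z}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\Cob}{\mathcal{C}ob}
\newcommand{\Vect}{\mathcal{V}ect}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bp}{\mathbf{p}}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\lk}{lk}

\title[Donaldson invariants and field theories]{Torus surgeries, and the non-existence of a (3+1) field theory for Donaldson invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

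\begin{document}

\begin{abstract}
We prove that the Donaldson invariants of closed 4-manifolds with $b^+>1$ are not the partition function of any (3+1)-dimensional topological quantum field theory in characteristic zero. The state spaces may be arbitrary $\zz/2$-graded vector spaces, the axioms need only hold up to sign, and the invariants may be renormalized by powers of two. We also prove that no nonzero multiple of the Seiberg-Witten series is the partition function of a field theory with cohomology classes.

The obstruction is arithmetic. In any field theory, the values on an explicit family of 4-manifolds with $b^+=2$ constrain certain supertraces on the state space of $S^1\times S^2$. For the gauge-theoretic values, these supertraces would need denominators that they cannot have.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
\label{sec:intro}

Donaldson's polynomials \cite{Don90} and Floer's instanton homology were among the examples that led Witten \cite{Witten} and Atiyah \cite{Atiyah} to the notion of a topological quantum field theory (TQFT). Yet they are only known to satisfy part of the axioms. Floer's groups are defined for homology spheres and admissible bundles \cite{Floer}, and the gluing formulas \cite{BDgluing,Don02} require hypotheses that keep reducible connections under control. The recent $\infty$-categorical instanton functor of Ye \cite{Ye} still excludes non-admissible 3-manifolds and closed 4-manifolds.

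One may hope that better state spaces would remove these restrictions. Cazassus \cite{Caz} records as an open problem whether Donaldson-Floer theory can be interpreted as a TQFT. He proposes to look for an extended one, possibly on cobordisms with cohomology classes, whose value on a closed 4-manifold is its Donaldson polynomial. He constructs a candidate for the $(1+1+1)$-dimensional part from Hamiltonian manifolds.

The known obstructions concern special theories. Unitary TQFTs \cite{FKNSWW} and semisimple TQFTs \cite{Reutter,RSP} do not distinguish homeomorphic closed simply connected 4-manifolds, but a theory coming from Floer homology is not expected to be of either kind. Gripaios and Randal-Williams \cite{GRW} obtain restrictions on arbitrary TQFTs, concerning exotic spheres of higher dimension.

In this paper we answer the question negatively, in characteristic zero. Throughout, $k$ is a field of characteristic zero. We use the word TQFT in a generous sense (Definition~\ref{def:tqft}): state spaces are $\zz/2$-graded, cobordism maps may be odd and are defined up to sign, and manifolds may carry a class in $H^2(\,\cdot\,;A)$ for an abelian group $A$. Thus the sign ambiguities of gauge theory play no role.

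Let $X$ be a closed connected oriented 4-manifold with $b^+(X)>1$. Let $w\in H^2(X;\zz/2)$ be the reduction of an integral class that is odd on some oriented surface. We write $D(X,w)$ for the degree zero Donaldson invariant (see \cite{Kro} for the case $b_1>0$). It is defined up to sign, and its various normalizations differ by powers of two. To cover them all at once, we use an $\ell$-adic valuation, by which we mean a real-valued valuation of $k$ extending the usual one of $\qq$.

\begin{theo}\label{th:donaldson}
Let $v$ be a $3$-adic valuation. There is no TQFT $Z$ with $\zz/2$-classes such that
\[
v(Z(X,w))=v(D(X,w))
\]
for all $(X,w)$ as above. In particular, no TQFT satisfies $Z(X,w)=\pm2^eD(X,w)$, even if the sign and the integer $e$ depend on $(X,w)$.

The same holds for TQFTs without classes, with $D$ replaced by the sum of the Seiberg-Witten invariants.
\end{theo}

Nothing is assumed here about the state spaces, or about the values of $Z$ when $b^+\leq1$.

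For a subgroup $A\subset k^\times$ and $a\in H^2(X;A)$, the Seiberg-Witten series is
\[
SW(X,a)=\sum_{\mathfrak s}SW(X,\mathfrak s)\,\langle c_1(\mathfrak s)\cup a,[X]\rangle\in k.
\]
The sum is over the spin$^c$ structures whose moduli space has dimension zero, and the bracket takes values in $A$. For trivial $A$ this is the sum in Theorem~\ref{th:donaldson}. Once classes are allowed, every odd prime gives an obstruction.

\begin{theo}\label{th:sw}
Let $\ell$ be an odd prime, $v$ an $\ell$-adic valuation, and $A\subset k^\times$ a subgroup of order $\ell$. There is no TQFT $Z$ with $A$-classes such that $v(Z(X,a))=v(SW(X,a))$ whenever $b^+(X)>1$.

Consequently, if $A\subset\cc^\times$ contains all roots of unity, then for no $c\neq0$ is there a complex TQFT with $A$-classes and $Z(X,a)=\pm c\,SW(X,a)$ whenever $b^+(X)>1$.
\end{theo}

In equivariant Floer theory one expects state spaces that are not finite dimensional, but finitely generated over a ring such as $H^*(BSU(2);\qq)$. Our last result allows these, and all constant multiples of $D$. In exchange it assumes a vanishing property of Floer's theory.

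\begin{theo}\label{th:modules}
Let $Z$ be an invariant of closed pairs $(X,w)$ with a Noetherian gluing law along 3-tori (Definition~\ref{def:noeth}). Suppose that $Z(X,w)=\pm c\,D(X,w)$ for all $(X,w)$ as in Theorem~\ref{th:donaldson}, and that $Z(S^1\times Y,w)=0$ whenever $w\in H^2(Y;\zz/2)$ is odd on an embedded sphere in $Y$. Then $c=0$.
\end{theo}

The three proofs use a single family of manifolds $S^1\times Y$, obtained by varying the surgery coefficients on a fixed link. The argument has three steps.
\begin{itemize}
\item Since $SL_3(\zz)$ acts on the state space of $T^3$, any partition function is a polynomial in these coefficients, on a sublattice.
\item Along certain lines through the origin we have $b^+=2$. So gauge theory gives the derivative of the polynomial in these directions.
\item Along the coordinate axes, $Y$ contains a nonseparating sphere. So the partial derivatives are supertraces on the state space of $S^1\times S^2$.
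\end{itemize}
The derivative given by gauge theory has a denominator. By taking connected sums with lens spaces, we show that the supertraces cannot account for it.

The numbers behind this obstruction are familiar. The Reidemeister torsion of $S^1\times S^2$ is $\sum_{n\geq1}nt^n=t/(1-t)^2$, and its Lescop invariant is $-1/12$ \cite{Lescop}. The closest earlier work is in physics. Rozansky and Witten \cite{RW} relate the Casson invariant to a sigma model with noncompact target. Mari\~no and Moore \cite{MM} compute the Donaldson-Witten partition function of $S^1\times Y$: they find the Lescop invariant for $b_1(Y)>1$, and a correction for $b_1(Y)=1$. Our point is that no choice of values for $b^+\leq1$ can complete the theory.

Let us also state the limits of these results. The manifolds that we use have $b^+=2$ and $b_1=3$, and we make no claim about theories that are only required to be correct on simply connected manifolds. Nor do we rule out theories defined on a restricted class of cobordisms, or those in which closed invariants arise from a secondary operation. In particular, the $(1+1+1)$-dimensional construction of \cite{Caz} is not affected.

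\vspace{.3cm}
\paragraph{\underline{Organization of the paper}}
In Section~\ref{sec:tqft} we define our field theories and prove the two general properties that we need. In Section~\ref{sec:family} we construct the family of 3-manifolds, and in Section~\ref{sec:gauge} we compute its gauge-theoretic invariants. The theorems are proved in Section~\ref{sec:proofs}. Section~\ref{sec:future} contains some questions.

\section{Field theories up to sign}
\label{sec:tqft}

Valuations extend to field extensions, so we may assume that $k$ is algebraically closed. All manifolds are smooth, compact and oriented.

\subsection{Definition}

\begin{defi}\label{def:tqft}(TQFT with classes)
Let $A$ be a discrete abelian group.
\begin{itemize}
\item The objects of $\Cob^A_{3+1}$ are closed 3-manifolds with a map to $K(A,2)$. The morphisms are cobordisms with such a map, up to diffeomorphism and homotopy relative to the boundary.
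\item The objects of $\Vect^\pm$ are finite dimensional $\zz/2$-graded $k$-vector spaces. The morphisms are homogeneous linear maps, even or odd, up to sign. The tensor product has the Koszul symmetry.
\end{itemize}
A \emph{TQFT with $A$-classes} is a symmetric monoidal functor
\[
Z\colon\Cob^A_{3+1}\to\Vect^\pm.
\]
\end{defi}

A closed 4-manifold $X$ with a class $a\in H^2(X;A)$ then has a \emph{partition function} $Z(X,a)\in k$, defined up to sign. If $X$ is obtained by gluing together the two ends of a cobordism $W$, the usual duality argument gives
\begin{equation}\label{eq:trace}
Z(X)=\pm\str Z(W),
\end{equation}
where $\str$ is the supertrace.

\begin{remark}(Extended theories and other targets)
Suppose that a theory takes values in the derived category of a nonzero commutative $\qq$-algebra. Its state spaces are dualizable, hence perfect. Passing to a residue field and taking cohomology gives a TQFT in our sense. Moreover, an extended theory, for instance a symmetric monoidal 3-functor on $\Cob_{1+1+1+1}$, restricts to closed 3-manifolds and their cobordisms. So Theorem~\ref{th:donaldson} also excludes extended theories with partition function $\pm2^eD$ whose top level consists of such complexes.
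\end{remark}

\begin{defi}\label{def:noeth}(Noetherian gluing law)
Let $Z(X,w)\in k/\pm1$ be an invariant of closed connected 4-manifolds with a class $w\in H^2(X;\zz/2)$. A \emph{Noetherian gluing law along 3-tori} for $Z$ consists of:
\begin{itemize}
\item a finitely generated module $V$ over a commutative Noetherian $\qq$-algebra $R$,
\item a homomorphism $SL_3(\zz)\to\mathrm{Aut}_R(V)/\pm1$ and an element $e\in V$,
\item a multi-additive map $Z_E\colon V^d\to k$ for each connected 4-manifold $E$ whose boundary is identified with $d$ copies of $T^3$, and each closed surface $w$ in its interior.
\end{itemize}
We require that if $X$ is obtained from $E$ by attaching copies of $T^2\times D^2$ with gluing maps $g_1,\dots,g_d\in SL_3(\zz)$, then
\[
Z(X,w)=\pm Z_E(g_1e,\dots,g_de).
\]
\end{defi}

Every TQFT with $\zz/2$-classes has such a law, with $R=k$ and $V=Z(T^3)$.

\subsection{Decorated 3-manifolds}

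We only evaluate $Z$ on products $S^1\times M$, where $M$ is a 3-manifold, possibly with boundary. It is \emph{decorated} in one of two ways.
\begin{itemize}
\item[(a)] $A=\zz/2$, and $M$ contains a properly embedded curve $w$. This defines a map $M\to K(\zz/2,2)$, constant away from $w$, which we pull back to $S^1\times M$. The case of trivial $A$ is included by ignoring $w$.
\item[(b)] $A\cong\zz/\ell$ for an odd prime $\ell$, and $M$ carries a principal $A$-bundle $\rho$. We use the composite
\[
S^1\times M\to S^1\times K(A,1)\to K(A,2),
\]
which represents the product of the generator of $H^1(S^1;\zz)$ with $\rho\in H^1(M;A)$.
\end{itemize}
In both cases we abbreviate $Z(S^1\times M)$ to $Z'(M)$.

\subsection{Polynomiality}

The following lemma is a classical commutator argument; compare \cite{Steinberg}. A \emph{transvection} is a conjugate of a nontrivial power of an elementary matrix.

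\begin{lemma}\label{lem:unipotent}
Let $G\to SL_3(\zz)$ be a homomorphism with finite kernel and image of finite index, and let $g\in G$ map to a transvection. Let $G$ act linearly on a finitely generated module $V$ over a commutative Noetherian $\qq$-algebra $R$. Then a positive power of $g$ acts unipotently.
\end{lemma}

\begin{proof}
By primary decomposition, $V$ embeds equivariantly in the sum of the modules $V_{\mathfrak p}/\mathfrak p^iV_{\mathfrak p}$, where $\mathfrak p$ runs over the finitely many associated primes and $i$ is large. Each summand is finite dimensional over a coefficient field of $R_{\mathfrak p}/\mathfrak p^iR_{\mathfrak p}$. So we may assume that $R$ is an algebraically closed field.

After a change of basis, the image of $g$ is central in the group of upper unitriangular matrices. The preimage of that group in $G$ is virtually polycyclic, so it has a torsion-free subgroup $H$ of finite index. Then $H$ embeds with finite index in the unitriangular group. In particular, its center is infinite cyclic and contains a nontrivial commutator $z=[h_1,h_2]$.

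The elements $h_1$ and $h_2$ preserve each generalized eigenspace of $z$. So $z$ has determinant one on each of them, and its eigenvalues are roots of unity. Finally, some positive power of $g$ is a power of $z$.
\end{proof}

Let $M$ be a decorated cobordism between closed surfaces, possibly empty. Let $C_1,\dots,C_d$ be a link in its interior, disjoint from $w$, with meridians $\mu_i$ and chosen longitudes $\lambda_i$. For $\bn\in\zz^d$, let $M(\bn)$ be the result of surgery with slopes $\mu_i+n_i\lambda_i$. It is again decorated. In case (a) we keep the curve $w$. In case (b) we assume that $\ell$ divides all the $n_i$, so that $\rho$ extends uniquely over the new solid tori.

\begin{prop}\label{prop:poly}(Polynomiality)
Let $Z$ be a TQFT. There are an integer $N\geq1$ and a polynomial $P$ in $d$ variables, whose coefficients are linear maps of a fixed parity, such that
\[
Z'(M(\bn))=\pm P(\bn)\qquad\text{for all }\bn\in(N\zz)^d.
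\]
For closed connected $M$ in case (a), the same holds if $Z$ only has a Noetherian gluing law.
\end{prop}

\begin{proof}
Let $T_i$ be the 3-torus bounding a neighborhood of $S^1\times C_i$, and $f_i$ its map to $K(A,2)$. Consider the pairs formed by a matrix $h\in SL_3(\zz)$ and a homotopy class of homotopies from $f_i$ to $f_i\circ h$. They form a group, which is an extension of a finite index subgroup of $SL_3(\zz)$ by the finite group $H^1(T_i;A)$. It acts up to sign on $Z(T_i)$, through mapping cylinders. So a further central extension by $\pm1$ acts linearly, and Lemma~\ref{lem:unipotent} applies to it.

The manifold $M(\bn)$ is obtained by cutting $M$ along the boundaries of the neighborhoods of the $C_i$, and regluing by the $n_i$-th powers of the Dehn twists along the $\lambda_i$. The $|A|$-th power of each twist lifts to an automorphism of the decorated torus, and its product with $S^1$ lies over a transvection. Hence, for a suitable multiple $N$ of $|A|$, the $N$-th power of the twist acts on $Z(T_i)$ as $\pm(1+\nu_i)$, with $\nu_i$ nilpotent.

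Let $e_i\in Z(T_i)$ be the vector of the neighborhood of $S^1\times C_i$. Up to sign, $Z'(M(\bn))$ is a fixed multilinear function of the vectors
\[
(1+\nu_i)^{n_i/N}e_i=\sum_{j\geq0}\binom{n_i/N}{j}\nu_i^je_i,
\]
and these are polynomial in $n_i$. For a Noetherian gluing law the proof is the same, since $Z_E$ is $\qq$-multilinear.
\end{proof}

This is an axiomatic counterpart of the linear surgery formula of Morgan, Mrowka and Szab\'o \cite{MMS}. We will replace $N$ by a multiple whenever convenient. Note that two polynomials which agree up to sign at each point of $(N\zz)^d$ have equal squares, so they agree up to a single sign.

\subsection{Integrality of supertraces}

\begin{lemma}\label{lem:integral}
Let $v$ be a valuation of $k$, and $V$ a finite dimensional $\zz/2$-graded vector space. Let $r$ be a homogeneous endomorphism of $V$, and $u$ an even automorphism of finite order that commutes with $r$. If the numbers $v(\str(ur^j))$, $j\geq1$, are bounded below, then $v(\str(ur^2))\geq0$.
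\end{lemma}

\begin{proof}
The generalized eigenspaces $V_\lambda$ of $r^2$ are graded and preserved by $u$. For $j\geq1$,
\[
\str(ur^{2j})=\sum_{\lambda\neq0}m_\lambda\lambda^j,\qquad m_\lambda=\str(u|_{V_\lambda}).
\]
Each $m_\lambda$ is an integral combination of roots of unity, so $v(m_\lambda)\geq0$. By inverting a Vandermonde matrix, we can write $m_\lambda\lambda^j$ as a combination of finitely many terms $\str(ur^{2(j+i)})$, $i\geq 0$, with coefficients independent of $j$. So $v(m_\lambda\lambda^j)$ is bounded below. Hence $v(\lambda)\geq0$ whenever $m_\lambda\neq0$.
\end{proof}

\section{A family of 3-manifolds}
\label{sec:family}

\subsection{Definition}

Write $S^2=\cc\cup\{\infty\}$ and $J=\{-2,-1,0,1,2\}\subset\cc$. In $S^1\times S^2$, consider the fibers
\[
K_j=S^1\times\{j\}\quad(j\in J),\qquad x=S^1\times\{\infty\}.
\]
Let $B=I\times D^2$ be a ball, where $I\subset S^1$ is an arc and $D^2\subset\cc$ is a disc with $J$ in its interior. Choose an unknot $U\subset B$, disjoint from the $K_j$, whose projection to $\cc$ has winding number $j$ around each point $j\in J$. To obtain one, take any knot with these winding numbers and change crossings.

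We view $S^1\times S^2$ as $0$-surgery on an unknot $O\subset S^3$ with exterior $S^1\times D^2$. The $K_j$ are then parallel meridians of $O$, and with suitable orientations
\[
\lk(K_j,O)=1,\qquad\lk(U,K_j)=j,\qquad\lk(U,O)=0.
\]
Write $L_p$ for $p$-surgery on an unknot, so that $L_0=S^1\times S^2$.

\begin{defi}\label{def:family}
For $\bn\in\zz^J$ and $m\in\zz$, let $Y(\bn,m)$ be obtained from $S^1\times S^2$ by $1/n_j$-surgery on each $K_j$ and $m$-surgery on $U$. For $\bp=(p_1,\dots,p_q)\in\zz^q$, with $q\geq0$, put
\begin{align*}
Y(\bn,m,\bp)&=Y(\bn,m)\,\#\,L_{p_1}\#\cdots\#L_{p_q},\\
S(p_0,\bp)&=(S^1\times S^2)\,\#\,L_{p_0}\#L_{p_1}\#\cdots\#L_{p_q}.
\end{align*}
The summands $L_{p_i}$ are decorated trivially. The first summands are decorated as follows.
\begin{itemize}
\item[(a)] On $Y(\bn,m)$ take $w=x\cup y$, where $y$ is a meridian of $U$. On $S^1\times S^2$ take $w=x$.
\item[(b)] On $S^1\times S^2$ take the bundle $\rho$ with holonomy $1\in\zz/\ell$ along $x$. It induces a bundle on $Y(\bn,m)$ when $\ell$ divides all the $n_j$.
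\end{itemize}
\end{defi}

For fixed $q$, both families are of the form considered in Proposition~\ref{prop:poly}. Indeed, $p$-surgery on a knot is surgery with slope $\mu+p\lambda$ on the core of its $0$-surgery, for a suitable longitude $\lambda$.

\subsection{The coordinate axes}

Let $(\mathbf e_j)$ be the standard basis of $\zz^J$.

\begin{lemma}\label{lem:axes}
The following hold for decorated manifolds.
\begin{enumerate}
\item In both cases, $Y(0,m,\bp)\cong S(m,\bp)$.
\item In case (a), $Y(n\mathbf e_j,0,\bp)\cong S(-n,\bp)$ if $j$ is even.
\item In case (b), the isomorphism class of $Y(n\mathbf e_j,0,\bp)$ does not depend on $j$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume $q=0$. Recall that if a knot meets an embedded sphere transversely in one point, then a neighborhood of their union is a punctured $S^1\times S^2$, in which the knot is a fiber. The complementary summand is obtained by cutting along the sphere and capping off.

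(1) Since $U$ is an unknot in a ball, $Y(0,m)=(S^1\times S^2)\#L_m$. This settles case (b). In case (a), the class of $w$ is represented by a knot meeting the nonseparating sphere once, and we apply the fact above.

(2) and (3). In $Y(0,0)$, the knot $K_j$ meets a sphere $\Sigma=\{\mathrm{pt}\}\times S^2$ disjoint from $B$ in one point. This gives a decomposition
\[
Y(0,0)=(S^1\times S^2)\#L_0,
\]
in which $K_j$ is a fiber of the first summand. All framings of a fiber are equivalent under diffeomorphisms of $S^1\times S^2$ covering the identity of $S^1$. So $1/n$-surgery on $K_j$ turns the first summand into $L_{-n}$. The class $\rho$ is dual to $\Sigma$, so it is the standard generator on the first summand and zero on the second. This proves (3).

The group $H_1(Y(0,0))$ is free on $x$ and $y$, and $[K_j]=x+jy$. Intersection with the nonseparating sphere of the summand $L_0$ is a nonzero homomorphism to $\zz/2$ that kills $[K_j]$. If $j$ is even, it therefore vanishes on $x$ and not on $y$. So $w$ is odd on this sphere, which survives the surgery on $K_j$. We conclude as in (1).
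\end{proof}

\subsection{Lines on which the first Betti number is two}
\label{ssec:lines}

\begin{defi}
A vector $\alpha\in\zz^J$ is \emph{balanced} if
\[
\sum_j\alpha_j=0,\qquad\sum_jj\alpha_j=0,\qquad\sigma:=\sum_jj^2\alpha_j\neq0.
\]
For balanced $\alpha$ and $n\geq1$, put $Y_n=Y(n\alpha,n\sigma)$. Let $M_n$ be the manifold obtained by doing only the surgeries on the $K_j$.
\end{defi}

The $K_j$ bound disjoint discs, each meeting $O$ once. Remove them from the surgery diagram of $M_n$ by Rolfsen twists. This subtracts
\[
n\sum_j\alpha_j\lk(C,K_j)\lk(C',K_j)
\]
from the linking number of any two other curves $C$ and $C'$, and changes framings by the same rule. Since $\alpha$ is balanced, $O$ remains a $0$-framed unknot, and still has linking number zero with $U$.

So $M_n\cong S^1\times S^2$, the curve $x$ generates its first homology, and $U$ is null-homologous. Moreover, let $C$ and $C'$ be disjoint curves that have the same linking numbers as $U$ with $O$ and with the $K_j$. Then
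\begin{equation}\label{eq:linking}
\lk_{M_n}(C,C')=\lk(C,C')-n\sigma.
\end{equation}
In particular, the parallel $U^+$ of $U$ with framing $n\sigma$ is the null-homologous longitude in $M_n$. Hence $Y_n$ is $0$-surgery on a null-homologous knot in $S^1\times S^2$, and $H_1(Y_n)=\zz x\oplus\zz y$.

Lift $U$ and $U^+$ to adjacent curves $\widehat U$ and $\widehat U^+$ in the universal cover $\rr\times S^2$ of $M_n$. Let $t$ generate the deck group, and consider the $\eta$-function of Kojima and Yamasaki \cite{KY}:
\[
\eta_n(t)=\sum_{i\in\zz}\lk(\widehat U^+,t^i\widehat U)\,t^i\in\Lambda:=\zz[t^{\pm1}].
\]
It is invariant under $t\mapsto t^{-1}$, and $\eta_n(1)=0$. Therefore
\[
\eta_n(t)=(2-t-t^{-1})\,\theta_n(t),\qquad\theta_n\in\Lambda.
\]
The polynomial $\theta_n$ depends on the choice of $U$, but the following properties do not.

\begin{prop}\label{prop:theta}
If $\zeta^n=1$ and $\zeta\neq1$, then
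\[
\theta_n(\zeta)=\frac{n\sigma}{2-\zeta-\zeta^{-1}}.
\]
Moreover,
\[
\frac{\theta_n(1)}{n}\equiv-\frac{\sigma(n^2-1)}{12}\pmod\zz.
\]
\end{prop}

\begin{proof}
In $H_1(M_n)$, the meridian $\mu_j$ of $K_j$ equals $-n\alpha_jx$, which is divisible by $n$. So, over the exterior of the $K_j$, the $n$-fold cyclic cover of $M_n$ is the standard cover that unwraps the factor $S^1$. The filling slope $\mu_j+n\alpha_j\lambda_j$ lifts to $\mu_j+\alpha_j\lambda_j$. Thus the cover is $M_1$.

The lifts $U_0,\dots,U_{n-1}$ of $U$ lie in disjoint balls of the surgery diagram. Each has the same linking numbers as $U$ with $O$ and the $K_j$. The lift $U_0^+$ of $U^+$ has framing $n\sigma$ in the diagram. By \eqref{eq:linking}, applied to $M_1$,
\[
\lk_{M_1}(U_0^+,U_0)=n\sigma-\sigma,\qquad\lk_{M_1}(U_0^+,U_i)=-\sigma\quad(i\neq0).
\]
Projecting a Seifert surface of $\widehat U^+$ to $M_1$ shows that these numbers are the sums of the coefficients of $\eta_n$ over the residue classes modulo $n$. Hence
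\[
\eta_n(t)\equiv n\sigma-\sigma(1+t+\dots+t^{n-1})\pmod{t^n-1},
\]
which gives the first formula.

Since $\theta_n$ has integer coefficients, $\sum_{\zeta^n=1}\theta_n(\zeta)$ is a multiple of $n$. The second formula now follows from the classical identity
\[
\sum_{\zeta^n=1,\ \zeta\neq1}\frac1{2-\zeta-\zeta^{-1}}=\sum_{i=1}^{n-1}\frac1{4\sin^2(\pi i/n)}=\frac{n^2-1}{12}.\qedhere
\]
\end{proof}

Let $M_n'$ be the result of $(+1)$-surgery on $U\subset M_n$, relative to $U^+$. It is a homology $S^1\times S^2$. The first homology of the complement of the lifts of $U$ in $\rr\times S^2$ is a free $\Lambda$-module, generated by a meridian. In this module, $\widehat U^+$ represents $\eta_n$. So the infinite cyclic covers of $Y_n$ and $M_n'$ have
\begin{equation}\label{eq:alexander}
H_1(Y_n;\Lambda)=\Lambda/(\eta_n),\qquad H_1(M_n';\Lambda)=\Lambda/(1+\eta_n).
\end{equation}
For $Y_n$, this cover is associated with the class $\xi\in H^1(Y_n;\zz)$ given by $\xi(x)=1$ and $\xi(y)=0$. If $\ell$ divides $n$, then $\xi$ reduces to $\rho$ modulo $\ell$.

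\section{Gauge-theoretic invariants of the family}
\label{sec:gauge}

In this section $\alpha$ is balanced, the integers $n,p_1,\dots,p_q$ are positive, and
\[
X=S^1\times Y(n\alpha,n\sigma,\bp).
\]
The 3-manifold factor has $b_1=2$, so $b^+(X)=2$.

\subsection{Donaldson invariants}

A pair $(Y,w)$ is \emph{admissible} if the curve $w$ has odd intersection with some closed oriented surface. Let $I(Y,w)$ be its $\zz/8$-graded instanton homology, and $\chi(Y,w)$ the Euler characteristic. We use three standard facts.

\begin{itemize}
\item[(F1)] (Trace formula, see \cite{Don02}) If $(Y,w)$ is admissible and $b_1(Y)>1$, then $D(S^1\times Y,w)=\pm2\chi(Y,w)$. Here $D$ is defined with the determinant one gauge group. Indeed, for a generic perturbation pulled back from $Y$, the solutions on the pulled back bundle are the constant trajectories. Each critical point closes up in two ways, by the elements $\pm1$ of its stabilizer, and is counted with the parity of its grading.

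\item[(F2)] (Floer's exact triangle, \cite{Floer,BDsurgery}, \cite[Th.~2.1]{Scaduto}) Let $K\subset Y\setminus w$ be a framed knot with meridian $\mu$, and let $Y_0(K)$ and $Y_1(K)$ be its $0$- and $1$-surgeries. If the three pairs below are admissible, there is an exact triangle
\[
\cdots\to I(Y,w)\to I(Y_0(K),w\cup\mu)\to I(Y_1(K),w)\to\cdots.
\]
The maps are induced by the 2-handle cobordisms. For the canonical $\zz/2$-gradings, such a cobordism between manifolds with the same $b_1$ has degree $b^+$ modulo $2$; see \cite[Sec.~4 and~10]{Scaduto}.

\item[(F3)] If $H_1(Y)=\zz$ and $w$ is a generator, then $\chi(Y,w)=\pm\Delta_Y''(1)$, where $\Delta_Y$ is the symmetrized Alexander polynomial. This combines Floer's triangle for a knot in a homology sphere, Taubes's theorem \cite{Taubes}, and Casson's surgery formula; see also \cite{Poudel}.
\end{itemize}

The next proposition is an instance of the relation between instanton homology and the Lescop invariant \cite{Poudel}. We give a proof, since we need it for a specific bundle in the presence of 2-torsion.

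\begin{prop}\label{prop:don}
$D(X,w)=\pm4\,\theta_n(1)\,p_1\cdots p_q$.
\end{prop}

\begin{proof}
Apply (F2) to the knot $U$ in $(M_n,x)$, with the framing $U^+$. The three pairs are $(M_n,x)$, $(Y_n,x\cup y)$ and $(M_n',x)$. The first is $S^1\times S^2$ with the nontrivial $SO(3)$-bundle, which has no flat connection. So $I(Y_n,w)\cong I(M_n',x)$ by a homogeneous map. By \eqref{eq:alexander} and (F3),
\[
\chi(Y_n,w)=\pm\eta_n''(1)=\pm2\theta_n(1).
\]

Now let $(Y,w)$ be any admissible pair and $p\geq1$. Surgeries on an unknot in a ball give the triad $Y$, $Y\#L_p$, $Y\#L_{p+1}$. By the cyclic symmetry of surgery triads, we may place the extra curve of (F2) in $Y$, where it is null-homologous. The cobordism from $Y$ to $Y\#L_p$ has $b^+=1$, and the other two have $b^+=0$. Hence
\[
\chi(Y\#L_{p+1},w)=\chi(Y\#L_p,w)+\chi(Y,w).
\]
Since $L_1=S^3$, we get $\chi(Y\#L_p,w)=p\,\chi(Y,w)$. We conclude with (F1).
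\end{proof}

\subsection{Seiberg-Witten invariants}

Let $Y$ be closed with $b_1(Y)>1$, and let $H=H_1(Y)/\mathrm{Tors}$. The Seiberg-Witten invariants of $S^1\times Y$ are supported on the spin$^c$ structures pulled back from $Y$, where they equal those of $Y$ \cite{Baldridge}. By the theorem of Meng and Taubes \cite{MT},
\[
\sum_{\mathfrak s}SW(Y,\mathfrak s)\,[\tfrac12\mathrm{PD}\,c_1(\mathfrak s)]\in\zz[H]
\]
is the Alexander polynomial $\Delta_Y$, up to a unit.

\begin{prop}\label{prop:sw}
The sum of the Seiberg-Witten invariants of $X$ is $\pm\theta_n(1)\,p_1\cdots p_q$.

In case (b), suppose that $\ell$ divides $n$. Let $a\in H^2(X;A)$ be the class defined by $\rho$, and let $\zeta\in A\subset k^\times$ correspond to $1\in\zz/\ell$. Then, up to a root of unity,
\[
SW(X,a)=\theta_n(\zeta^2)\,p_1\cdots p_q.
\]
\end{prop}

\begin{proof}
For closed $Y$ with $b_1(Y)>1$, the first elementary ideal of $H_1(Y,\mathrm{pt};\zz[H])$ is $\mathfrak m^2\cdot(\Delta_Y)$, where $\mathfrak m$ is the augmentation ideal \cite[Th.~5.1]{McMullen}. Take $Y=Y_n$ and change coefficients along $\xi\colon\zz[H]\to\Lambda$. By \eqref{eq:alexander}, the module becomes $\Lambda\oplus\Lambda/(\eta_n)$. So $(t-1)^2\xi(\Delta_{Y_n})$ equals $\eta_n$ up to a unit of $\Lambda$, and $\xi(\Delta_{Y_n})$ equals $\theta_n$ up to a unit.

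Connected sum with $L_p$ multiplies the Alexander polynomial by $p$. The two formulas follow by evaluating at $t=1$ and at $t=\zeta^{\pm2}$, since $\theta_n$ is symmetric.
\end{proof}

\section{Proofs of the theorems}
\label{sec:proofs}

\subsection{The derivatives of the partition function}

Let $Z$ be a TQFT, in case (a) or (b). Apply Proposition~\ref{prop:poly} to the cobordisms $([0,1]\times S^2)\#L_p$. In case (a) they are decorated by the arc $[0,1]\times\{\infty\}$, and in case (b) by the trivial bundle. We obtain a polynomial $P(p)$ with values in the endomorphisms of the corresponding state space $V$ of $S^1\times S^2$. Put
\[
r=\frac{dP}{dp}(0).
\]

In case (a), let $u$ be the identity of $V$. In case (b), let $u$ represent the action of the generating deck transformation of the trivial bundle over $S^2$. Then $u^\ell=\pm1$, and $u$ commutes with each $P(p)$, $p\in N\zz$, up to sign. Since $\ell$ is odd, it follows that $u$ is even and commutes with each of these $P(p)$. So it commutes with $r$. In both cases, \eqref{eq:trace} gives
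\begin{equation}\label{eq:model}
Z'(S(p_0,\bp))=\pm\str\big(uP(p_0)P(p_1)\cdots P(p_q)\big),\qquad p_i\in N\zz.
\end{equation}

Now fix $q\geq0$. By Proposition~\ref{prop:poly}, there is a polynomial $F$ such that
\[
Z'(Y(\bn,m,\bp))=\pm F(\bn,m,\bp)
\]
when all the variables lie in $N\zz$. Let $a_j$ be the coefficient of the monomial $n_jp_1\cdots p_q$ in $F$, and let $b$ be the coefficient of $mp_1\cdots p_q$. These numbers depend on $q$, whereas $u$ and $r$ do not.

\begin{lemma}\label{lem:partial}
We have $b=\pm\str(ur^{q+1})$. In case (a), $a_j=\pm b$ for even $j$. In case (b), $a_j=\pm a_0$ for all $j$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:axes}(1), the polynomial $F(0,m,\bp)$ equals the right-hand side of \eqref{eq:model} at $p_0=m$, up to a single sign. Comparing the coefficients of $mp_1\cdots p_q$ gives the first claim. The other two follow in the same way from parts (2) and (3) of that lemma.
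\end{proof}

\begin{lemma}\label{lem:directional}
Let $v$ be an $\ell$-adic valuation, for any prime $\ell$, and let $\alpha$ be balanced. Suppose that there is $\delta\in\rr$ such that
\[
v\big(F(n\alpha,n\sigma,\bp)\big)=v(np_1\cdots p_q)+\delta
\]
for all positive $n,p_1,\dots,p_q\in N\zz$. Then
\[
v\Big(\sum_j\alpha_ja_j+\sigma b\Big)=\delta.
\]
\end{lemma}

\begin{proof}
Polynomials are continuous for the topology defined by $v$. Let one of the variables $n,p_1,\dots,p_q$ run through the values $N\ell^i$, $i\to\infty$, with the others fixed. This shows that $F(n\alpha,n\sigma,\bp)$ vanishes on a Zariski dense subset of each coordinate hyperplane. Hence it equals $np_1\cdots p_q\,G(n,\bp)$ for a polynomial $G$.

We have $v(G)=\delta$ at all positive points of the lattice, so $v(G(0))=\delta$ by continuity. Finally, $G(0)$ is the coefficient of $np_1\cdots p_q$ in $F(n\alpha,n\sigma,\bp)$, which is $\sum_j\alpha_ja_j+\sigma b$.
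\end{proof}

\subsection{Proof of Theorem~\ref{th:donaldson}}

Suppose that $Z$ exists. We are in case (a). Take
\[
(\alpha_{-2},\dots,\alpha_2)=(1,0,-2,0,1),\qquad\sigma=8,
\]
and assume that $3$ divides $N$. For positive $n\in N\zz$, Proposition~\ref{prop:theta} gives $\theta_n(1)/n\in\frac23+\zz$. Therefore
\begin{equation}\label{eq:three}
v(\theta_n(1))=v(n)-1.
\end{equation}
By Proposition~\ref{prop:don}, or Proposition~\ref{prop:sw} in the Seiberg-Witten case, Lemma~\ref{lem:directional} applies with $\delta=-1$. So
\[
v(a_{-2}-2a_0+a_2+8b)=-1.
\]

By Lemma~\ref{lem:partial}, the quantity in parentheses is $d_q\str(r^{q+1})$, where $d_q=\pm1\pm2\pm1\pm8$. This is an even integer with $4\leq|d_q|\leq12$, so $v(d_q)\in\{0,1\}$. It follows that
\[
v(\str(r^{q+1}))\in\{-1,-2\}\qquad\text{for every }q\geq0.
\]
These valuations are bounded below and negative, contradicting Lemma~\ref{lem:integral}.

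Every field of characteristic zero has a $3$-adic valuation, and $v(\pm2^e)=0$. This gives the statement about $\pm2^eD$.\qed

\subsection{Proof of Theorem~\ref{th:sw}}

Suppose that $Z$ exists. We are in case (b). Fix $q\geq0$. By Lemma~\ref{lem:partial}, the five numbers $a_j$ take at most two values. So $a_h=a_i=a_j$ for some $h<i<j$. Set
\[
\alpha_h=j-i,\qquad\alpha_i=h-j,\qquad\alpha_j=i-h,
\]
and let the other two entries of $\alpha$ be zero. Then $\alpha$ is balanced, with $\sigma=(i-h)(j-i)(j-h)$, and $\alpha_ha_h+\alpha_ia_i+\alpha_ja_j=0$.

Since $\zeta^2$ is a primitive $\ell$-th root of unity, $v(2-\zeta^2-\zeta^{-2})=2/(\ell-1)$. By Propositions~\ref{prop:theta} and~\ref{prop:sw}, Lemma~\ref{lem:directional} applies with $\delta=v(\sigma)-2/(\ell-1)$. So $v(\sigma b)=\delta$, that is,
\[
v(\str(ur^{q+1}))=-\frac2{\ell-1}.
\]
This holds for every $q\geq0$, contradicting Lemma~\ref{lem:integral}.

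For the last statement, choose an odd prime $\ell$ and an $\ell$-adic valuation of $\cc$ with $v(c)=0$. If $c$ is algebraic, all but finitely many primes will do. If $c$ is transcendental, extend the Gauss valuation of $\qq(c)$. Then restrict the theory to classes with values in the $\ell$-th roots of unity.\qed

\subsection{Proof of Theorem~\ref{th:modules}}

Take $q=0$ and any $3$-adic valuation $v$. The polynomial $F$ exists by the last sentence of Proposition~\ref{prop:poly}. By parts (1) and (2) of Lemma~\ref{lem:axes} and the vanishing hypothesis, $F$ vanishes on the $m$-axis, and on the $n_j$-axis for even $j$. Hence
\[
a_{-2}=a_0=a_2=b=0.
\]
Suppose that $c\neq0$, and take $\alpha=(1,0,-2,0,1)$. By Proposition~\ref{prop:don} and \eqref{eq:three}, the hypothesis of Lemma~\ref{lem:directional} holds with $\delta=v(c)-1$. That lemma only uses that $F$ is a polynomial. It gives $a_{-2}-2a_0+a_2+8b\neq0$, a contradiction.\qed

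\begin{remark}(Floer's groups as state spaces)
This proof only uses the products $S^1\times Y$ with $(Y,w)$ admissible, on which the partition function of a TQFT is $\pm$ the superdimension of $Z(Y,w)$. So it also shows that for no $c\neq0$ is there a TQFT in which $Z(Y,w)$ has superdimension $\pm c\,\chi(Y,w)$ for all admissible pairs. In particular, Floer's functor on admissible bundles, with coefficients in $k$, does not extend to a TQFT.
\end{remark}

\section{Future directions}
\label{sec:future}

\subsection{Multiples of the Donaldson invariant}

Theorem~\ref{th:donaldson} does not exclude a TQFT with partition function $12D$ for $b^+>1$. By Theorem~\ref{th:modules}, such a theory would have a nonzero state space on $S^1\times S^2$ with the nontrivial bundle, where there is no flat connection.

\begin{question}
Is some nonzero multiple of the degree zero Donaldson invariant, for $b^+>1$, the partition function of a TQFT?
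\end{question}

\subsection{Larger values of $b^+$}

Our argument only needs first derivatives in the variables $\bn$ and $m$. This is possible because one surgery on $Y(0,0)$ takes us from $b^+=2$ to $b^+=1$. Starting from a larger $b^+$ would require control of higher derivatives.

\begin{question}
Do Theorems~\ref{th:donaldson} and~\ref{th:sw} remain true if agreement is only required for $b^+\geq b_0$, for any fixed $b_0$ and arbitrary $b_1$?
\end{question}

\subsection{Positive characteristic}

In characteristic $p$ a unipotent matrix has finite order. So Proposition~\ref{prop:poly} becomes a periodicity statement, and there is no derivative to take.

\begin{question}
For which primes $p$ are the Donaldson invariants modulo $p$, on all closed 4-manifolds with $b^+>1$, the partition function of a TQFT?
\end{question}

\end{document}
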